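\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{df}{Definition}[section]
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}
\newtheorem{lm}[df]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\be}{\boldsymbol{e}_3}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Stable Self-Similar Formation of a Corner by a Vortex Filament with Axial Flow Attached to a Wall}
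\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe singularities of the initial-boundary value problem for a vortex filament with positive axial flow, which Aiki and Iguchi solved locally in time. We prove that it has a self-similar blow-up regime which is asymptotically stable in the energy space. The curvature concentrates at the wall at the rate $(T-t)^{-1/3}$ with a Painlev\'e II profile, and the filament forms a corner whose angle depends neither on the data nor on the strength of the axial flow. We also show that every singularity of nearly minimal size is of this type, that every singularity of finite size has the same rate, and that blow-up occurs for an open and dense set of data.
\end{abstract}

\section{Introduction}
This paper is concerned with the singularities of the following initial-boundary value problem, in which $\alpha>0$.
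\begin{equation}\label{vf}
\left\{
\begin{array}{ll}
\bv_t=\bv\times\bv_{ss}+\alpha\big\{\bv_{sss}+\frac32\bv_{ss}\times(\bv\times\bv_s)+\frac32\bv_s\times(\bv\times\bv_{ss})\big\}, & s>0,\ t>0,\\
\bv(s,0)=\bv_0(s), & s>0,\\
\bv(0,t)=\be,\quad \bv_s(0,t)=\boldsymbol{0}, & t>0.
\end{array}\right.
\end{equation}
Here, $\bv=\bx_s$ is the unit tangent of a vortex filament $\bx(s,t)$ with arc length $s$, the vector $\be=(0,0,1)$ is normal to the wall, and $\alpha$ measures the flow along the filament. The curve itself moves by
\begin{equation}\label{curve}
\bx_t=\bv\times\bv_s+\alpha\big(\bv_{ss}+\tfrac32|\bv_s|^2\bv\big).
\end{equation}
The model is due to Fukumoto and Miyazaki \cite{FM}. Nishiyama and Tani \cite{NT} proved that its Cauchy problem is globally solvable, and Aiki and Iguchi \cite{AI0} proved the same for the half space problem without axial flow. With a view to the motion of a tornado, Aiki and Iguchi developed a linear theory for (\ref{vf}) in \cite{AI1} and used it in \cite{AI2} to solve (\ref{vf}) locally in time. Our aim is to find out what happens to these solutions afterwards.

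The answer involves the unique positive solution of the Painlev\'e II problem
\begin{equation}\label{P2}
Q''=yQ-2Q^3\quad(y>0),\qquad Q(0)=0,\qquad Q(\infty)=0 .
\end{equation}
Our main result, Theorem \ref{main}, shows that for a set of smooth data which is open in the energy topology, the solution blows up at a finite time $T$ and its curvature satisfies
\[
|\bv_s(s,t)|\approx\frac{2}{\ell(t)}\,Q\Big(\frac{s}{\ell(t)}\Big),\qquad \ell(t)=\big(3\alpha(T-t)\big)^{1/3},
\]
with a relative error which is a positive power of $T-t$. The filament converges to a $C^1$ curve whose tangent at the foot is no longer $\be$. It has turned through the universal angle
\[
\theta=2\int_0^\infty Q\,\dd y\in\big(\pi,\tfrac32\pi\big).
\]
Two further results apply to data far from the profile. Theorem \ref{generic} gives an explicit criterion for blow-up and shows that it holds on an open and dense set of data. In Theorem \ref{general} we measure the size of a singularity by the scale invariant quantity $\lim_{t\to T}\int s|\bv_s|^2\dd s$. This size is at least $4\int yQ^2\dd y$. Whenever it is finite, the blow-up rate is $(T-t)^{-1/3}$, and whenever it is close to the minimum, the singularity is the corner just described.

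Corners are known to form for filaments without boundary. Guti\'errez, Rivas, and Vega \cite{GRV} analyzed the self-similar solutions for $\alpha=0$, and Banica and Vega \cite{BV} studied their stability. For the third order flow alone, Perelman and Vega \cite{PV} constructed self-similar planar curves, and Correia and C\^ote \cite{CC} constructed solutions of the modified KdV equation which behave at the singular time like a small self-similar solution plus a prescribed perturbation. All these solutions have infinite energy. Stable self-similar blow-up with finite energy was obtained for slightly supercritical equations by Merle, Rapha\"el, and Szeftel \cite{MRS} and by Lan \cite{Lan}, who perturb from the critical soliton. On the half-line, Sakhnovich \cite{Sa} used the evolution of a Weyl function to exclude bounded global solutions of certain problems for the KdV equation, and Wu \cite{Wu} proved blow-up for the derivative Schr\"odinger equation by a virial identity. The first of these two works is the closest in spirit to our section 4. Neither describes a stable profile.

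The perturbative approach is not available for (\ref{vf}). The equation is subcritical, the singularity is fed by bending energy which enters through the boundary, and $Q$ is a large function with no closed formula. The main difficulty is therefore to exclude unstable and neutral modes of a non-self-adjoint third order operator. We do this by two exact positive identities, without numerical computation. The first uses the weight $-Q'/Q$, which Martel \cite{Ma} and Martel and Merle \cite{MM} used for solitons. The second uses a Darboux transformation and the weight $\int \dd y/Q$. The passage from a Liouville property to asymptotic stability also follows the strategy of \cite{MM}. For large data, our tool is a monotone quantity. It comes from restricting the Lax pair to the boundary, as in the method of Fokas \cite{Fo}.

The paper is organized as follows. Section 2 fixes the notation and recalls the local theory. In section 3, we pass to the Hirota equation and derive the basic estimates. In section 4, we prove the monotonicity formula and generic blow-up. Section 5 treats the profile and the linearized problem, and in section 6 we prove the main theorem. Section 7 deals with general singularities and lists what remains open.

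\section{Function Spaces and Local Solvability}
We write $\|\cdot\|_m$ for the norm of $H^m=H^m(\mathbf R_+)$, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2$. Scalar functions may be complex valued, integrals without limits are over $\mathbf R_+$, and a prime is a derivative in $y$. We set
\[
H^1_0=\{f\in H^1;\ f(0)=0\},\qquad \Sigma=\{f\in H^1_0;\ \sqrt y f\in L^2\},\qquad \Lambda f=(yf)',
\]
and $L^2_w$ is the space with norm $\|f\|_w=\|\e^{-y/2}f\|$. Summing the usual interpolation inequality over unit intervals gives, for every $\kappa>0$,
\begin{equation}\label{interp}
|f'(0)|^2+\|f'\|_w^2\le\kappa\|f''\|_w^2+C_\kappa\|f\|_w^2 .
\end{equation}

Replacing $\bv(s,t)$ by $\bv(\alpha s,\alpha^2t)$, we assume from now on that $\alpha=1$. We also fix an integer $m\ge1$.
\begin{df}
We denote by $\cA$ the set of $\bv_0$ with $|\bv_0|=1$ and $\bv_{0s}\in H^{2+3m}$ which satisfy the compatibility conditions for {\rm(\ref{vf})} up to order $m$. It carries the distance $\|\bv_{0s}-\tilde\bv_{0s}\|_{2+3m}$. The subset $\cA_+$ consists of the data with $\int_0^s\bv_0\cdot\be\ge cs$ for some $c>0$ and all $s$.
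\end{df}
The compatibility conditions say that the boundary conditions and their first $m$ time derivatives, computed from the equation, hold at $t=0$. They involve only derivatives of $\bv_0$ at $s=0$, and they hold if $\bv_0=\be$ near $s=0$. Data in $\cA_+$ describe filaments which lie above the wall. We use the following result.
\begin{pr}[{\cite[Theorem 2.1]{AI2}}]\label{local}
For $\bv_0\in\cA$ there is $T_0>0$, depending on $\|\bv_{0s}\|_2$, such that {\rm(\ref{vf})} has a unique solution with $|\bv|=1$ and $\partial_t^j\bv_s\in L^\infty(0,T_0;H^{2+3(m-j)})$ for $0\le j\le m$.
\end{pr}
We always consider the maximal solution and call its lifespan $T$. If $T<\infty$, then $\|\bv_s(t)\|_2$ is unbounded.

\section{Transformation and Basic Estimates}
\subsection{The Hasimoto Transformation}
We use the transformation of Hasimoto \cite{Ha} with a frame fixed at the wall. Define a complex normal vector $\bn$ by $\bn_s=-(\bv_s\cdot\bn)\bv$ and $\bn(0,t)=(1,\ii,0)$, where the dot product is bilinear. With $u=\frac12\bv_s\cdot\bn$ we have
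\begin{equation}\label{frame}
\bv_s=\bar u\bn+u\bar\bn,\qquad \bn_s=-2u\bv,\qquad |\bv_s|=2|u| .
\end{equation}
Set
\[
z=u_s+\ii u,\qquad F=z_s+2|u|^2u,\qquad p(t)=u_s(0,t).
\]
The equation in (\ref{vf}) reads $\bv_t\cdot\bn=2F$. Hence $\bn_t=-2F\bv+\ii\Theta\bn$ with a real function $\Theta$ which vanishes at $s=0$. The relation $\bn_{st}=\bn_{ts}$ gives
\begin{equation}\label{gauge}
u_t=F_s+\ii\Theta u,\qquad \Theta_s=4\Im(\bar uF),
\end{equation}
so that $\Theta=2|u|^2+4\Im(\bar uu_s)$. The boundary conditions give $u=F=0$ at $s=0$. Thus $u$ solves the Hirota equation
\begin{equation}\label{H}
\left\{
\begin{array}{ll}
u_t=u_{sss}+\ii u_{ss}+6|u|^2u_s+2\ii|u|^2u, & s>0,\ 0<t<T,\\
u(0,t)=0,\quad u_{ss}(0,t)+\ii u_s(0,t)=0, & 0<t<T.
\end{array}\right.
\end{equation}
On compact subintervals of $[0,T)$ it belongs to $L^\infty(H^5)\cap C(H^4)\cap C^1(H^1)$, which justifies the computations below.

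By (\ref{frame}), $\bv_0$ and $u_0=u(\cdot,0)$ determine each other. Convergence in $\cA$ is equivalent to convergence of $u_0$ in $H^{2+3m}$, since in either case the frames converge locally uniformly. Changing $u_0$ within $H^{2+3m}$ away from $s=0$ keeps the datum in $\cA$.

\subsection{Conservation Laws and Continuation}
For a smooth weight $\zeta(s)$ which is bounded together with its derivatives, (\ref{H}) gives
\begin{equation}\label{mass}
\frac{\dd}{\dd t}\int\zeta|u|^2=\zeta(0)|p|^2+\int\zeta_s\big\{3|u_s|^2+2\Im(\bar uu_s)-3|u|^4\big\}-\int\zeta_{sss}|u|^2 .
\end{equation}
We define
\[
M=\|u\|^2,\quad P=M+\int\Im(\bar uu_s),\quad E=\int\big(|z|^2-|u|^4\big),\quad I=\int s|u|^2 .
\]
\begin{lm}\label{cons}
We have $M_t=|p|^2$, the quantities $P$ and $E$ are constant, and
\begin{equation}\label{H1}
\|u_s\|^2\le C(|E|+M+M^3).
\end{equation}
If $I(0)<\infty$, then $I_t=3E-4P+M$. If $T<\infty$, then $M(t)\to\infty$ as $t\to T$.
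\end{lm}
\pf The formula for $M_t$ is (\ref{mass}) with $\zeta=1$. Since $u_{ss}(0,t)=-\ii p$,
\[
\frac{\dd}{\dd t}\int\Im(\bar uu_s)=2\Im\int\bar u_tu_s=-2|p|^2+|p|^2,
\]
so $P$ is constant. By (\ref{gauge}),
\[
E_t=-2\Re\int(\bar F_s-\ii\Theta\bar u)(F+\ii z)=-\int\Big(|F|^2+\Theta|u|^2+\frac14\Theta^2\Big)_s=0 .
\]
Together with $\|u\|_{L^\infty}^2\le\|u\|\|u_s\|$, this yields (\ref{H1}). The formula for $I_t$ follows from (\ref{mass}) by approximating the weight $s$ with bounded weights.

Suppose that $T<\infty$ and that $M$ is bounded, so that $\|u\|_1$ is bounded. We write $\simeq$ for equality up to terms bounded by $C(1+\|u_{ss}\|^2)$. Such terms include $|p|^4$ and $\int|u_s|^3|u_{ss}|$. Put $A_1=\int(|u|^2)_s|u_{ss}|^2$ and $A_2=\Re\int uu_s\bar u_{ss}^2$. At $s=0$ we have $z_s=0$ and $z_{ss}=u_t=0$. So the linear terms do not contribute to the derivative of $\|z_s\|^2$, and
\[
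\frac{\dd}{\dd t}\|z_s\|^2\simeq12\Re\int\bar z_s\big\{|u|^2z_{ss}+2(|u|^2)_su_{ss}+(|u|^2)_{ss}u_s\big\}\simeq24A_1+12A_2 .
\]
Using $2gg_{sss}=(g^2)_{sss}-3(g_s^2)_s$ and its Hermitian version, we also find
\[
\frac{\dd}{\dd t}\int|u|^2|u_s|^2\simeq3A_1,\qquad \frac{\dd}{\dd t}\Re\int u^2\bar u_s^2\simeq6A_2 .
\]
Gronwall's inequality for $\|z_s\|^2-8\int|u|^2|u_s|^2-2\Re\int u^2\bar u_s^2$ now bounds $\|u\|_2$, and hence $\|\bv_s\|_2$. This contradicts Proposition \ref{local}. As $M$ is nondecreasing, it tends to infinity. \epf

\subsection{A Weighted Energy Estimate}
After rescaling, we will meet equations of the form
\begin{equation}\label{feq}
f_\tau=f'''+\ii\lambda f''+6|f|^2f'+2\ii\lambda|f|^2f+\sigma\Lambda f+\ii\tilde\sigma f+G,\qquad f(0,\tau)=0,
\end{equation}
where $\lambda\in[0,1]$, $\sigma$, and $\tilde\sigma$ are real functions of $\tau$. The term $\sigma\Lambda f$ will come from a time dependent dilation. Its contribution to an integral is computed by the chain rule, so no decay of $yf'$ is needed. Put
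\[
\varphi=1+\e^{-y},\qquad \Phi(f)=\|f\|^2+\int\varphi\big(|f'|^2-|f|^4\big).
\]
The next estimate is a form of the smoothing effect of Kato \cite{Ka}.
\begin{lm}\label{energy}
If $f$ solves {\rm(\ref{feq})} and $|f|\le K$, then
\begin{align*}
\frac{\dd}{\dd\tau}\Phi(f)+\|f''\|_w^2\le{}&\sigma\Big\{\|f\|^2+\int(3\varphi-y\varphi')\big(|f'|^2-|f|^4\big)\Big\}\\
&+C_K\big(|f''(0)|^2+\|f\|_w^2+\|\e^{y/2}G\|^2\big).
\end{align*}
\end{lm}
\pf The term $\sigma\Lambda f$ produces the expression in braces, and $\ii\tilde\sigma f$ produces nothing. With $H=f''+2|f|^2f$ and $j=\Im(\bar ff')$, the other terms in (\ref{feq}) are $Y+G$, where $Y=H'+\ii\lambda H+4\ii jf$. Their sum vanishes at $y=0$, so they contribute
\[
|f'(0)|^2+2\Re(G,f)-2\Re\int(\varphi\bar H+\varphi'\bar f')(Y+G).
\]
Since $j'=\Im(\bar fH)$, the part which contains $Y$ equals
\[
2|H(0)|^2-2\Re(\bar f'H)(0)+\int\varphi'\big\{|H|^2+2\Re(\bar f''H)-4j^2\big\}+2\Re\int(\varphi''-\ii\lambda\varphi')\bar f'H .
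\]
This is at most $-2\|f''\|_w^2+C_K(|f''(0)|^2+|f'(0)|^2+\|f'\|_w^2+\|f\|_w^2)$. We estimate the terms with $G$ by the Schwarz inequality and conclude by (\ref{interp}). \epf

\section{Blow-up for Generic Data}
\subsection{A Monotone Quantity at the Boundary}
For $u\in L^2$ and $\Re k>0$, we consider the Zakharov--Shabat system
\begin{equation}\label{ZS}
a_s=ub,\qquad b_s=kb-\bar ua .
\end{equation}
Every solution satisfies
\begin{equation}\label{norm}
(|a|^2+|b|^2)_s=2\Re k\,|b|^2 ,
\end{equation}
so a solution which tends to zero at infinity is trivial. The solution which tends to $(1,0)$, called the Jost solution, is obtained from
\[
a(s)=1-\int_s^\infty ub\,\dd s',\qquad b(s)=\int_s^\infty\e^{-k(s'-s)}\bar ua\,\dd s' .
\]
These equations define a contraction for bounded $a$ on $(S,\infty)$ as soon as $\int_S^\infty|u|^2<\Re k$, and we continue to $s=0$ by (\ref{ZS}). The Jost solution is holomorphic in $k$ and depends smoothly on $u\in L^2$ in the uniform norm. By (\ref{norm}), it satisfies $|a|^2+|b|^2\le1$. We set
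\[
B(k,u)=b(0),\qquad D(k,u)=|a(0)|^2-|b(0)|^2\in[-1,1].
\]
Both are unchanged when $(k,u)$ is replaced by $(\lambda k,\lambda u(\lambda\,\cdot))$.
\begin{pr}\label{mono}
For every solution of {\rm(\ref{H})} and every $k>0$,
\[
\frac{\dd}{\dd t}D(k,u(t))=-2k^3|B(k,u(t))|^2 .
\]
\end{pr}
\pf Write (\ref{ZS}) as $\psi_s={\rm U}\psi$ for the Jost solution $\psi=(a,b)^{\rm T}$, and put
\[
{\rm V}=\begin{pmatrix}\frac{\ii}2\Theta-k|u|^2 & F-kz+k^2u\\ -\bar F-k\bar z-k^2\bar u & k^3-\ii k^2-\frac{\ii}2\Theta+k|u|^2\end{pmatrix}.
\]
The relations (\ref{gauge}) give ${\rm U}_t-{\rm V}_s+[{\rm U},{\rm V}]=0$. So $\psi_t-{\rm V}\psi$ solves (\ref{ZS}). It tends to zero at infinity and therefore vanishes. At $s=0$ we have $u=F=\Theta=0$ and $z=p$, whence
\[
a_t=-kpb,\qquad b_t=-k\bar pa+(k^3-\ii k^2)b .
\]
The unknown boundary value $p$ cancels in the derivative of $|a|^2-|b|^2$. \epf

We will also need an elementary case of uniqueness in the inverse spectral problem.
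\begin{lm}\label{inverse}
If $B(k,u)=0$ for all $k>0$, then $u=0$.
\end{lm}
\pf By analyticity, $B(k,u)=0$ for $\Re k>0$. Let $(\tilde a,\tilde b)$ solve (\ref{ZS}) with the value $(1,0)$ at $s=0$. It is entire in $k$. Put $k_0=2\|u\|^2+1$. For $\Re k\le k_0$ it is bounded by $\e^{k_0s}$, by (\ref{norm}). For $\Re k\ge k_0$ it equals $(a,b)/a(0)$, and $|a(0)-1|\le\|u\|^2/\Re k\le\frac12$. By Liouville's theorem it does not depend on $k$. Then (\ref{ZS}) forces $\tilde b=0$, $\tilde a=1$, and $u=0$. \epf

\subsection{Perturbation of the Data}
Since $|B|^2\ge-D$, Proposition \ref{mono} gives $-D(k,u(t))\ge-\e^{2k^3t}D(k,u_0)$. The left-hand side is at most one, so the lifespan is finite if $D(k,u_0)<0$ for some $k>0$. This condition is open. We show that it is dense.

Cutting off $u_0$ over a distant unit interval, we may assume that $u_0=0$ and that $\bv_0$ equals a constant $\bnu$ for $s\ge S$. If $\bv_0\in\cA_+$, we cut at a point where $\bv_0\cdot\be\ge c/2$. Then the new datum is in $\cA_+$ and $\bnu\cdot\be>0$. For other data we achieve $\bnu\cdot\be>0$ by attaching an arc $\kappa g(\kappa(s-S))$ with a suitable $g\in C_0^\infty(\mathbf R_+)$ and a small $\kappa$, and then enlarging $S$.

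Next we attach a large loop. Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For $R$ large and $k$ small, set
\[
u^k=u_0+\zeta(s-S)\,k\sech\xi,\qquad \xi=k(s-S)-R .
\]
Then $\|u^k-u_0\|_{2+3m}=O(k^{1/2})$. For $s\ge S+1$, the Jost solution of $u^k$ with parameter $k$ is $(a,b)=\frac12\sech\xi\,(\e^{\xi},1)$. Let $(\bv,\bn)$ be the frame of $u^k$, and put
\[
\boldsymbol h=(|a|^2-|b|^2)\bv+a\bar b\bar\bn+\bar ab\bn .
\]
By (\ref{frame}) and (\ref{ZS}), $\boldsymbol h_s=k(a\bar b\bar\bn+\bar ab\bn-2|b|^2\bv)=O(k)$. Since $D(k,u^k)=\boldsymbol h(0)\cdot\be$, evaluating $\boldsymbol h$ at $S+1$ gives
\[
\limsup_{k\to0}D(k,u^k)\le\tfrac14\sech^2R\,\big\{-(1-\e^{-2R})\,\bnu\cdot\be+2\e^{-R}\big\},
\]
which is negative for large $R$.

The loop is planar, and its tangent makes the angle $4\arctan\e^\xi+O(\e^{-R})$ with $\bnu$. Considering $\xi\le-R/2$ and $\xi\ge-R/2$ separately, we get $\int_S^s|\bv-\bnu|\le C(s-S)/R$ for all $s\ge S$. So for large $R$ the construction preserves $\cA_+$. We have proved the following.
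\begin{Th}\label{generic}
Let $\mathcal O$ be the set of $\bv_0\in\cA$ such that $D(k,u_0)<0$ for some $k>0$. For such data,
\[
T\le\frac1{2k^3}\log\frac1{|D(k,u_0)|}\qquad\text{and}\qquad\lim_{t\to T}\|\bv_s(t)\|=\infty .
\]
The set $\mathcal O$ is open and dense in $\cA$, and $\mathcal O\cap\cA_+$ is dense in $\cA_+$.
\end{Th}

\section{Construction and Linear Stability of the Profile}
\subsection{Construction of $Q$}
As in Weinstein \cite{We}, we obtain the profile from a sharp inequality. For $f\in\Sigma$ and $R>0$, we have $\|f\|^2\le R^2\|f'\|^2+R^{-1}\|\sqrt yf\|^2$. Hence
\begin{equation}\label{Mbound}
\|f\|^3\le C\|f'\|\,\|\sqrt yf\|^2,
\end{equation}
and
\begin{equation}\label{GN}
I_*:=\inf_{f\in\Sigma\setminus\{0\}}\frac{\|f'\|^2\|\sqrt yf\|^2}{\int|f|^4}>0 .
\end{equation}
We set $q=6Q^2-y$, and we denote by $L$ the operator $-\partial_y^2-q$ with the Dirichlet condition. Its spectrum is discrete.
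\begin{lm}\label{profile}
Problem {\rm(\ref{P2})} has a unique positive solution $Q$, and
$\|Q'\|^2=\|\sqrt yQ\|^2=\int Q^4=I_*$.
A sequence in $\Sigma$ for which $\|f'\|^2$, $\|\sqrt yf\|^2$, and $\int|f|^4$ all tend to $I_*$ has a subsequence converging in $\Sigma$ to some $\e^{\ii\gamma}Q$. The operator $L$ has trivial kernel and at most one negative eigenvalue.
\end{lm}
\pf By multiplication and dilation, a minimizing sequence for (\ref{GN}) can be normalized so that the three quantities tend to $I_*$. The embedding $\Sigma\subset L^4$ is compact, so such a sequence has a subsequence converging strongly to a minimizer $f$. It satisfies $f''=(y-2|f|^2)f$, and so does the minimizer $|f|$. Hence $|f|>0$ for $y>0$ and $f=\e^{\ii\gamma}|f|$. Every solution of (\ref{P2}) is asymptotic to a multiple of the Airy function, and differentiation shows that
\begin{equation}\label{N}
N:=Q'^2-yQ^2+Q^4=\int_y^\infty Q^2>0 .
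\end{equation}

For uniqueness we use a quotient argument as in Shioji and Watanabe \cite{SW}. Let $Q_1$, $Q_2$ be positive solutions with $Q_2'(0)>Q_1'(0)$. Put $g=Q_2/Q_1$ and $Z=g^2N_1-N_2$. Then
\[
(Q_1^2g')'=2Q_1Q_2(Q_1^2-Q_2^2),\qquad Z'=2gg'N_1,\qquad Z(0)=0 .
\]
Thus $g'<0$ for small $y>0$. At a first positive zero of $g'$, the first equation would force $g<1$, and then $Z=Q_2^2(Q_1^2-Q_2^2)>0$, contrary to the second. So $g$ and $Z$ decrease strictly on $\mathbf R_+$. This is impossible, because $Z(\infty)=0$.

Now let $f''+qf=0$, $f(0)=0$, and $f'(0)=1$. Put $g=f/Q$ and $Z=gN-Q'f'+Q''f$. Then
\[
(Q^2g')'=-4Q^4g,\qquad Z'=g'N,\qquad Z(0)=0 .
\]
At a first positive zero of $g'$ we would have $g<0$ and $Z=-gQ^4>0$. So again $g$ and $Z$ decrease strictly. If $f$ were in $L^2$, then $g$ would be bounded and $Z(\infty)=0$. Hence $\ker L=\{0\}$. Since $f$ has at most one positive zero, Sturm's theorem gives the last claim. \epf

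\begin{lm}\label{angle}
The number $\theta=2\int Q$ satisfies $\pi<\theta<\frac32\pi$.
\end{lm}
\pf Put $\vartheta=2\int_y^\infty Q$ and $\Omega=(Q^2-\frac y2+\ii Q')\e^{-\ii\vartheta}+\frac y2$. By (\ref{P2}), $\Omega'=\frac12(1-\e^{-\ii\vartheta})$ and $\Omega(\infty)=0$. Hence $Q'(0)\sin\theta=\Re\Omega(0)<0$, so $\theta>\pi$.

With $\ell=(-3t)^{1/3}$, the function $\ell^{-1}Q(s/\ell)$ solves (\ref{H}) with all terms containing $\ii$ removed. The proof of Proposition \ref{mono} applies with the same terms removed, and it shows that $D(k,Q)$ is nondecreasing in $k$. As $Q$ decays rapidly, its Jost solution is continuous up to $k=0$. Write it as a positive multiple of $(\cos\frac\phi2,\sin\frac\phi2)$ with $\phi=0$ at $y=\infty$. Then $\phi(0)$ equals $\theta$ for $k=0$ and tends to $0$ as $k\to\infty$, and $D$ has the sign of $\cos\phi(0)$. If $\theta\ge\frac32\pi$, then $D$ would vanish at some $k$ and be negative at a larger one. \epf

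\subsection{Absence of Unstable and Neutral Modes}
The profile is a stationary solution of $U_\tau=U'''+6|U|^2U'-\Lambda U$. The linearized operator is $\cL f=\cL_+\Re f+\ii\cL_-\Im f$, where
\[
\cL_+f=(f''+qf)',\qquad \cL_-f=f'''+qf'-f .
\]
Shifts of the blow-up time and rotations about $\be$ account for the relations
\[
L\Lambda Q=-3yQ,\qquad \cL_+\Lambda Q=3\Lambda Q,\qquad \cL_-Q=0 .
\]
The next proposition is the heart of the stability proof.
\begin{pr}\label{modes}
Let $\Re\mu\ge0$ and $\beta\in\mathbf C$, and let $f\in H^1\cap C^\infty([0,\infty))$ satisfy $f(0)=f''(0)=0$.
\begin{itemize}
\item[{\rm(i)}] If $\cL_+f=\mu f+\beta\Lambda Q$, then $f$ is a multiple of $\Lambda Q$.
\item[{\rm(ii)}] If $\cL_-f=\mu f+\beta Q$, then $f$ is a multiple of $Q$.
\end{itemize}
\end{pr}
\pf We call a function fast if it and each of its derivatives are $O(y^C\exp(-\frac23y^{3/2}))$ for some $C$. The equation $f'''-yf'-(\mu+1)f=0$ has three solutions which behave like $y^{-1-\mu}$ and $y^{\mu/2-1/4}\exp(\pm\frac23y^{3/2})$, with expansions that can be differentiated. The remaining coefficients of $\cL_\pm$ are $O(\exp(-y^{3/2}))$. By Levinson's theorem and variation of constants (see \cite[Chapters 3 and 5]{CL}), in both cases
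\begin{equation}\label{asy}
f=c_0f_0+(\text{a fast function}),\qquad f_0\sim y^{-1-\mu}.
\end{equation}

Put $r=-Q'/Q$. Then $r=-1/y+O(y^2)$ at zero. At infinity, $r\sim\sqrt y$ and $r'$, $r''$ are bounded. By (\ref{P2}) and (\ref{N}),
\begin{equation}\label{r}
r'=r^2-y+2Q^2=Q^2+\frac N{Q^2}>0,\qquad r''+qr=3rr'-r^3-1 .
\end{equation}
We write $\equiv$ for equality up to an exact derivative. For a real weight $\zeta$,
\begin{equation}\label{vir}
2\Re(\zeta\bar WW''')\equiv3\zeta'|W'|^2-\zeta'''|W|^2 .
\end{equation}

(i) Put $W=f''+qf$, so that $W(0)=0$ and $W'=\mu f+\beta\Lambda Q$.

Suppose first that $\Re\mu>0$. By (\ref{asy}), $f\in\Sigma$ and $W(\infty)=0$. Let $\langle\cdot,\cdot\rangle_L$ be the Hermitian form of $L$ on $\Sigma$. We have $\langle\Lambda Q,\Lambda Q\rangle_L=-3\int yQ(yQ)'=0$. Then, successively,
\[
0=\int(3yQW)'=-(\mu+3)\langle f,\Lambda Q\rangle_L,\qquad 0=\int(|W|^2)'=-2\Re\mu\,\langle f,f\rangle_L .
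\]
So the form vanishes on the span of $f$ and $\Lambda Q$. By Lemma \ref{profile} it is positive definite on a subspace of codimension one, so this span has dimension one.

Suppose next that $\Re\mu=0$. Subtracting a multiple of $\Lambda Q$, we may assume that $\beta=0$. If $\mu=0$, then $W=0$, and $f=0$ because $\ker L=\{0\}$. If $\mu\neq0$, then $|W|^2-2\Re(\mu f\bar f')$ has zero derivative and vanishes at $y=0$. It tends to $|c_0|^2$ at infinity, so $c_0=0$ and $W$ is fast. Moreover,
\[
W'''+qW'=\mu W,\qquad W(0)=W'(0)=0 .
\]
We multiply by $2r\bar W$ and take the real part. By (\ref{vir}) and (\ref{r}),
\[
0\equiv3r'|W'|^2-(3rr'-r^3)'|W|^2\equiv3r'|W'+rW|^2 .
\]
The boundary terms at zero are $O(y)$, since $W=O(y^2)$. This gives the first identity,
\begin{equation}\label{id1}
\int\Big(Q^2+\frac N{Q^2}\Big)|W'+rW|^2=0 .
\end{equation}
So $W$ is a multiple of $Q$. As $W'(0)=0$, we get $W=0$ and $f=W'/\mu=0$.

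(ii) Put $g=(f/Q)'$ and $h=Qg=f'+rf$. Both are smooth up to $y=0$. Since $f''(0)=Q''(0)=0$, we have $g=O(y)$ and $h=O(y^2)$. With $\rho=q-3r'$,
\[
(\partial_y+r)\cL_-=\big(\partial_y^3+\rho\,\partial_y+\tfrac12\rho'\big)(\partial_y+r).
\]
Indeed, the coefficients of $\partial_y^j$ for $j\ge1$ agree by (\ref{r}), and both sides annihilate $Q$. Hence
\begin{equation}\label{heq}
h'''+\rho h'+\tfrac12\rho'h=\mu h,
\end{equation}
and so
\[
2\Re\mu\int_0^y|h|^2=2\Re(\bar hh'')-|h'|^2+\rho|h|^2=-|c_0|^2y^{-2\Re\mu}+o(1)\qquad(y\to\infty).
\]
If $\Re\mu>0$, this gives $h=0$. If $\Re\mu=0$, it gives $c_0=0$, so $h$ is fast. In that case we multiply (\ref{heq}) by $2\zeta\bar h$, where $\zeta=\int_1^yQ^{-1}$, and take the real part. Since $\zeta'''=(r'+r^2)/Q$ and $Q''=(r^2-r')Q$,
\begin{align*}
0&\equiv3Q|g'-rg|^2-(r'+r^2+\rho)Q|g|^2\\
&\equiv3Q|g'|^2+(5r'-r^2-q)Q|g|^2 .
\end{align*}
By (\ref{r}), $5r'-r^2-q=4N/Q^2$. The boundary terms vanish at zero because $\zeta=O(|\log y|)$ and $h=O(y^2)$. They vanish at infinity because they contain two fast factors and only one factor of size $1/Q$. This gives the second identity,
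\begin{equation}\label{id2}
\int\Big(3Q|g'|^2+\frac{4N}Q|g|^2\Big)=0 .
\end{equation}
Thus $g=0$ in all cases, and $f$ is a multiple of $Q$. \epf

\subsection{A Liouville Property}
We fix a real $\chi\in C_0^\infty(\mathbf R_+)$ with $(Q,\chi)=(\Lambda Q,\chi)=1$, and consider
\begin{equation}\label{lin}
\left\{
\begin{array}{ll}
f_\tau=\cL f+\omega_1\Lambda Q-\ii\omega_2Q, & y>0,\ \tau<0,\\
f(0,\tau)=f''(0,\tau)=0,\quad (f(\tau),\chi)=0, & \tau<0,
\end{array}\right.
\end{equation}
with bounded real functions $\omega_1(\tau)$, $\omega_2(\tau)$. We call $f\in L^\infty(-\infty,0;H^1_0)$ a weak solution if $(f,\chi)=0$ and the equation holds against all $\phi\in C_0^\infty([0,\infty)\times(-\infty,0))$ with $\phi'(0,\tau)=0$, where $\int f'''\phi$ is read as $-\int f\phi'''$. Testing with $\chi$ shows that $\omega_1$ and $\omega_2$ are real linear functionals of $f(\tau)$, bounded by $C\|f(\tau)\|_w$.
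\begin{pr}\label{liouville}
Every weak solution of {\rm(\ref{lin})} in $L^\infty(-\infty,0;H^1_0)$ is zero.
\end{pr}
\pf Let $\cV$ be the real vector space of solutions on $(-\infty,0]$ all of whose $\tau$ derivatives are bounded in $H^1_0$. By mollification in $\tau$, it suffices to show that $\cV=\{0\}$. By the equation, elements of $\cV$ are smooth, their derivatives grow at most polynomially in $y$, and they satisfy the boundary conditions classically.

We repeat the computation of Lemma \ref{energy} without the nonlinear terms, with $\lambda=0$, $\sigma=-1$, and
$G=6Q^2f'+12QQ'\Re f+\omega_1\Lambda Q-\ii\omega_2Q$.
To justify it, we first replace the constant weight $1$ by $\e^{-\kappa y}$ in both $\|f\|^2$ and $\varphi$. The additional terms are bounded above by $C\kappa\|f\|_1^2$, so we can let $\kappa\to0$. Since $\|\e^{y/2}G\|\le C(\|f\|_w+\|f'\|_w)$, we obtain from (\ref{interp}) that
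\begin{equation}\label{LY}
\|f(\tau)\|_1^2\le C\e^{-c(\tau-\tau_0)}\|f(\tau_0)\|_1^2+C\int_{\tau_0}^\tau\|f\|_w^2\,\dd\tau'\qquad(\tau_0\le\tau\le0).
\end{equation}

We claim that $X=\{f(0);\,f\in\cV\}$ has finite dimension, and prove it by the usual contraction of volumes. Fix $\tau_1$ with $C\e^{-c\tau_1}\le\frac18$. By (\ref{LY}) and Gronwall's inequality, $\mathcal S:f(-\tau_1)\mapsto f(0)$ is a well defined operator on $\{f(-\tau_1);\,f\in\cV\}$, bounded in the $H^1$ norm. The map from $f(-\tau_1)$ to $f\in L^2(-\tau_1,0;L^2_w)$ is compact, because $H^1\subset L^2_w$ is compact and $f_\tau$ is controlled in $H^{-2}_{\rm loc}$. By (\ref{LY}), $\mathcal S$ therefore has norm at most $\frac12$ on a subspace of some finite codimension $n$. So it multiplies $d$-dimensional volumes by at most $(1+\|\mathcal S\|)^n2^{n-d}$, which is less than $\frac12$ for large $d$. For any $f_1,\dots,f_d\in\cV$, the volume spanned by the $f_i(-j\tau_1)$ is bounded in $j$. Hence the volume spanned by the $f_i(0)$ is zero, and $\dim X<d$.

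The space $\cV$ is invariant under $\partial_\tau$ and under backward shifts. So the right-hand side of (\ref{lin}) defines a linear map of $X$ into itself, and elements of $\cV$ solve a linear ordinary differential equation in $X$. The real and imaginary parts decouple. If one of them has a nonzero solution which is bounded for $\tau\le0$, then after complexification there is an eigenvalue with $\Re\mu\ge0$. By Proposition \ref{modes}, its eigenfunction is a multiple of $\Lambda Q$ or of $Q$. It is also orthogonal to $\chi$, which is a contradiction. \epf

\section{Formation of a Corner}
\subsection{Convergence to the Profile}
Let $\bv_0\in\cA$, and suppose that for some $\lambda_0>0$ and $\gamma_0\in\mathbf R$ the number
\begin{equation}\label{data}
\delta:=\big\|\lambda_0\e^{-\ii\gamma_0}u_0(\lambda_0\,\cdot)-Q\big\|_1+\lambda_0^{1/2}
\end{equation}
is small. As long as a dilation and rotation of $u(t)$ is close to $Q$, the implicit function theorem and the choice of $\chi$ give $C^1$ functions $\lambda(t)>0$ and $\gamma(t)$ such that
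\[
U(y,\tau):=\lambda\e^{-\ii\gamma}u(\lambda y,t)=Q(y)+\ve(y,\tau),\qquad(\ve,\chi)=0,\qquad \tau=\int_0^t\lambda^{-3}\dd t' .
\]
Put $\omega=(\omega_1,\omega_2)=(\lambda_\tau/\lambda+1,\gamma_\tau)$. Then $\ve$ solves (\ref{feq}) with $\sigma=\omega_1-1$, $\tilde\sigma=-\omega_2$, and
\[
G=\omega_1\Lambda Q-\ii\omega_2Q+\ii\lambda Q''+6\big(|U|^2U'-Q^2Q'-|\ve|^2\ve'\big)+2\ii\lambda\big(|U|^2U-|\ve|^2\ve\big).
\]
The second boundary condition becomes $\ve''(0)=-\ii\lambda U'(0)$.

We set $\Psi=\Phi(\ve)+\lambda$. While $\|\ve\|_1$ and $\lambda$ are small, $\Psi$ is comparable to $\|\ve\|_1^2+\lambda$. In particular $\Psi(0)\le C\delta^2$. Testing the equation with $\chi$, and noting that each term of $G$ contains a rapidly decaying factor, we get
\begin{equation}\label{omega}
|\omega|+\|\e^{y/2}G\|\le C\big(\|\ve\|_w+\|\ve'\|_w+\lambda\big).
\end{equation}
So $\sigma=\lambda_\tau/\lambda\le-\frac12$. We apply Lemma \ref{energy}, absorb $\|\ve'\|_w^2$ and $|\ve'(0)|^2$ by (\ref{interp}), and absorb $C\lambda^2$ by $\lambda_\tau\le-\lambda/2$. The result is
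\begin{equation}\label{Psi}
\Psi_\tau+c\Psi+\tfrac12\|\ve''\|_w^2\le C\|\ve\|_w^2 .
\end{equation}
\begin{lm}\label{step}
There are $\tau_*,\kappa_*>0$, independent of the solution, such that $\Psi\le\kappa^2\le\kappa_*^2$ on $[\tau_0-\tau_*,\tau_0]$ implies $\Psi(\tau_0)\le\kappa^2/4$.
\end{lm}
\pf Otherwise, after shifting $\tau$, there are solutions with $\Psi_n\le\kappa_n^2$ on $[-n,0]$, $\Psi_n(0)>\kappa_n^2/4$, and $\kappa_n\to0$. Put $f_n=\ve_n/\kappa_n$. Then $f_n$ is bounded in $L^\infty(H^1_0)$. By (\ref{Psi}), $f_n''$ is bounded in $L^2_{\rm loc}(L^2_w)$, and by (\ref{omega}), $\omega/\kappa_n$ is bounded. The equation bounds $f_{n\tau}$ in $H^{-2}_{\rm loc}$. So a subsequence converges in $L^2_{\rm loc}((-\infty,0];L^2_w)$ to some $f\in L^\infty(-\infty,0;H^1_0)$, and $\omega/\kappa_n$ converges weakly.

Since $\lambda_n\le\kappa_n^2$, every term in the equation for $f_n$ which contains $\lambda_n$, or is at least quadratic in $(\ve_n,\omega)$, tends to zero. By (\ref{interp}), so does $f_n''(0)=-\ii\lambda_n\kappa_n^{-1}U_n'(0)$, in $L^2_{\rm loc}$. Thus $f$ is a weak solution of (\ref{lin}), and $f=0$ by Proposition \ref{liouville}. Now (\ref{Psi}) gives the contradiction
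\[
\frac14<\frac{\Psi_n(0)}{\kappa_n^2}\le\e^{-cn}+C\int_{-n}^0\e^{c\tau}\|f_n\|_w^2\,\dd\tau\to0 .
\]
\epf

By (\ref{Psi}) and Gronwall's inequality, $\Psi<\kappa^2:=C_1\delta^2$ for $\tau\le\tau_*$, with an absolute constant $C_1$. Let $\delta$ be small. Lemma \ref{step} shows that $\Psi$ cannot reach $\kappa^2$ later, so the decomposition persists on $[0,T)$. By induction, it also shows that $\Psi\le4^{-j}\kappa^2$ for $\tau\ge j\tau_*$. The range of $\tau$ is all of $[0,\infty)$. Otherwise $T$ would be finite and $M\le C/\lambda$ would be bounded, contrary to Lemma \ref{cons}. Hence, for some $\eta\in(0,\frac14]$,
\[
\|\ve\|_1+|\omega|\le C\delta\e^{-\eta\tau}.
\]
Integrating $\omega$, we find $\gamma_*$ and $\lambda_*=\lambda_0(1+O(\delta))$ such that
\[
|\gamma-\gamma_*|+|\lambda\e^{\tau}/\lambda_*-1|\le C\delta\e^{-\eta\tau},\qquad T-t=\int_\tau^\infty\lambda^3\,\dd\tau'=\frac{\lambda^3}3\big(1+O(\delta\e^{-\eta\tau})\big).
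\]
With $\ell=\ell(t)=(3(T-t))^{1/3}$, it follows that
\begin{equation}\label{conv}
\big\|\ell\,\e^{-\ii\gamma_*}u(\ell\,\cdot,t)-Q\big\|_1\le C\delta(\ell/\lambda_0)^\eta\qquad(0\le t<T).
\end{equation}

\subsection{The Filament at the Blow-up Time}
In this subsection the constants may depend on the solution. Write $u=\ell^{-1}\e^{\ii\gamma_*}Q(s/\ell)+\tilde u$. By (\ref{conv}),
\begin{equation}\label{rem}
\|\tilde u\|^2\le C\ell^{2\eta-1},\qquad\|\tilde u_s\|^2\le C\ell^{2\eta-3}.
\end{equation}
By (\ref{curve}), $\|\bx_t\|\le C\ell^{-3/2}$. Since $\dd t=-\ell^2\dd\ell$, we get $\|\bx(t')-\bx(t)\|\le C\ell(t)^{3/2}$ for $t<t'<T$. This difference has Lipschitz constant at most two, so there is a curve $\bx^*$ with
\begin{equation}\label{xstar}
\|\bx(t)-\bx^*\|_{L^\infty}\le C\ell(t).
\end{equation}

For small $R>0$, define $t_R$ by $\ell(t_R)=R^{1+\eta}$. For $t\ge t_R$, the rapid decay of $Q$ shows that $u$ itself satisfies the bounds (\ref{rem}) on $s\ge R/2$. We use (\ref{mass}) with a nondecreasing weight which rises from zero at $R/2$ to one at $R$. Its right-hand side is at most $CR^{-1}\ell^{2\eta-3}$. Integrating from $t_R$ yields
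\begin{equation}\label{ext}
\int_R^\infty|u(t)|^2\le CR^{(1+\eta)(2\eta-1)}+CR^{2\eta-1}\le CR^{\eta-1}\qquad(t_R\le t<T).
\end{equation}
So $\bv(t)$ is uniformly H\"older continuous on $[R,\infty)$, and by (\ref{xstar}) it converges there uniformly to $\bv^*=\bx^*_s$. Moreover $\int_R^{2R}|\bv^*_s|\le CR^{\eta/2}$. Summing over dyadic $R$, we see that $\bv^*$ has a limit at zero, attained at the rate $s^{\eta/2}$.

It remains to identify this limit. If $u=\ell^{-1}\e^{\ii\gamma_*}Q(s/\ell)$ in (\ref{frame}), then $\bv$ turns in a fixed vertical plane through the angle $2\int_0^{s/\ell}Q$. It tends rapidly to
\begin{equation}\label{nu}
\bnu_*=(\sin\theta\cos\gamma_*,\ \sin\theta\sin\gamma_*,\ \cos\theta).
\end{equation}
Since (\ref{frame}) generates rotations, adding $\tilde u(t_R)$ changes the frame on $[0,R]$ by at most $C\int_0^R|\tilde u(t_R)|\le CR^{\eta/2}$. Hence $\bx(R,t_R)-\bx(0,t_R)=R\bnu_*+O(R^{1+\eta/2})$. By (\ref{xstar}) the same holds for $\bx^*$, so the limit is $\bnu_*$. This completes the proof of the main theorem.

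\begin{Th}\label{main}
There are constants $\delta_*,\eta,C>0$ with the following property. Let $\bv_0\in\cA$, and suppose that the number $\delta$ in {\rm(\ref{data})} is less than $\delta_*$ for some $\lambda_0$ and $\gamma_0$. Then the solution of {\rm(\ref{vf})} with $\alpha=1$ blows up at a time $T$ with $|3T\lambda_0^{-3}-1|\le C\delta$, and there is $\gamma_*\in\mathbf R$ such that the following hold.
\begin{itemize}
\item[{\rm(i)}] With $\ell=(3(T-t))^{1/3}$, the rescaled solution converges in $H^1$ to the Painlev\'e profile $Q$, with the estimate {\rm(\ref{conv})}.
\item[{\rm(ii)}] The filament converges uniformly to a curve $\bx^*\in C^1([0,\infty))$. For each $R>0$, the tangent converges uniformly on $[R,\infty)$ and $\int_R^\infty|\bv_s|^2$ stays bounded.
\item[{\rm(iii)}] Although $\bx_s(0,t)=\be$ for $t<T$, we have $\bx^*_s(s)=\bnu_*+O(s^{\eta/2})$, where $\bnu_*$ is given by {\rm(\ref{nu})} and $\theta=2\int Q\in(\pi,\frac32\pi)$.
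\end{itemize}
\end{Th}
The hypothesis is open for the $H^1$ norm of $u_0$. It is satisfied by smooth data, because $C_0^\infty(\mathbf R_+)$ is dense in $H^1_0$ and every $u_0\in C_0^\infty(\mathbf R_+)$ comes from a datum in $\cA$.

\section{The Case of General Singularities}
Now let $u$ be any solution with $T<\infty$. Take $t_0$ close to $T$, put $\lambda=1/M(t_0)$, and let $t_1$ be the first time at which $M=2M(t_0)$. We set
\[
U(y,\tau)=\lambda u(\lambda y,t_0+\lambda^3\tau),\qquad 0\le\tau\le\tau_1:=(t_1-t_0)\lambda^{-3}.
\]
Then $1\le\|U\|^2\le2$, and (\ref{H1}) gives $\|U\|_1\le K$ with an absolute constant $K$. Lemma \ref{energy} with $\sigma=0$ and $G=0$, together with (\ref{interp}), gives $\int_0^{\tau_1}\|U''\|_w^2\dd\tau\le C(1+\tau_1)$. Since $M_t=|p|^2$,
\[
1=\int_0^{\tau_1}|U'(0,\tau)|^2\dd\tau\le C\kappa(1+\tau_1)+2C_\kappa\tau_1
\]
for every $\kappa>0$. Hence $\tau_1\ge c$, and $T-t_0\ge cM(t_0)^{-3}$.

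Suppose next that $I(0)<\infty$. By Lemma \ref{cons}, $I$ increases near $T$ and has a limit $I(T)\le\infty$. This limit is finite exactly when $\int_0^TM\,\dd t<\infty$. Assume that it is finite. Then $U(\tau)$ stays in the set
\[
\{f\in\Sigma;\ \|f\|\ge1,\ \|f\|_1\le K,\ \|\sqrt yf\|^2\le I(T)\},
\]
which is compact in $L^2$. By Lemma \ref{inverse} and the continuity of $B$, there are $k_1,\dots,k_n>0$ and $c>0$ such that $\sum_jk_j^3|B(k_j,f)|^2\ge c$ on this set. On the other hand, Proposition \ref{mono} with $k=k_j/\lambda$ and the bound $|D|\le1$ give
\[
\int_0^{\tau_1}k_j^3|B(k_j,U(\tau))|^2\dd\tau\le1 .
\]
Thus $\tau_1\le n/c$, that is, $M$ doubles within the time $CM^{-3}$. Summing over successive doublings, we get $T-t_0\le CM(t_0)^{-3}$. Moreover, $\|u\|_{L^\infty}$ is comparable to $M$, because $M\le2I^{1/2}\|u\|_{L^\infty}$ and $\|u\|_{L^\infty}^2\le\|u\|\|u_s\|\le CM^2$.

Finally, still with $I(T)<\infty$, (\ref{Mbound}) shows that $\|u_s\|\to\infty$. We choose a new scale $\lambda(t)\to0$ so that $U=\lambda u(\lambda\,\cdot,t)$ satisfies $\|U'\|^2=I_*$. Then $\|U\|$ is bounded by (\ref{Mbound}), and
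\[
\int|U|^4=\|U'+\ii\lambda U\|^2-\lambda^3E\to I_*,\qquad \|\sqrt yU\|^2\to I(T).
\]
By (\ref{GN}), $I(T)\ge I_*$. By the compactness in Lemma \ref{profile}, there is an absolute constant $\delta_1>0$ such that, if $I(T)<I_*+\delta_1$, then $U$ is within $\delta_*/2$ of some $\e^{\ii\gamma}Q$ in $H^1$ for all $t$ near $T$. Theorem \ref{main} then applies from such a time on. We have reached our last theorem.

\begin{Th}\label{general}
Let $\bv_0\in\cA$ and $T<\infty$. Then $\|\bv_s(t)\|^2\ge c(T-t)^{-1/3}$ near $T$, with an absolute constant $c>0$. If $\int s|\bv_{0s}|^2<\infty$, the limit $I(T)=\frac14\lim_{t\to T}\int s|\bv_s|^2$ exists in $[I_*,\infty]$, where $I_*=\int yQ^2$, and the following hold.
\begin{itemize}
\item[{\rm(i)}] If $I(T)<\infty$, or equivalently $\int_0^T\|\bv_s\|^2\dd t<\infty$, then $\|\bv_s(t)\|^2$ and $\|\bv_s(t)\|_{L^\infty}$ are both comparable to $(T-t)^{-1/3}$ near $T$.
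\item[{\rm(ii)}] If $I(T)<I_*+\delta_1$, where $\delta_1>0$ is an absolute constant, then from some time on the solution is described by Theorem {\rm\ref{main}}. In particular, it forms a corner with the angle $\theta$.
\end{itemize}
\end{Th}
The lower bound $I_*$ is sharp. If the datum in Theorem \ref{main} is also within $\delta$ of the profile in $\Sigma$ after rescaling, then $I_t=3E-4P+M$ gives $I(T)=I_*+O(\delta)$.

We end with the limits of these results. We have not shown that the generic singularity of Theorem \ref{generic} is the corner of Theorem \ref{main}. We have not identified the profile when $I(T)$ is large, nor excluded $I(T)=\infty$. Also, (\ref{vf}) contains no condition which keeps the filament above the wall. Since $\cos\theta<0$, the filaments of Theorem \ref{main} pass through the plane of the wall near their foot before the corner is complete. A model which is meant to describe the fluid up to that time must therefore include a further interaction with the wall.

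\end{document}
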